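\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zt}{\zeta}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\kob}{{\sf k}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\smoo}{\mathcal{C}}

\begin{document}

\title[Uniform squeezing and function theory]{H\"older estimates, the Bergman projection
and peak points on holomorphic homogeneous regular domains of finite type}
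\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\Subset\C^n$ be a smoothly bounded domain of finite type whose squeezing function has a
positive lower bound. We prove that $\dbar u=f$ has a H\"older continuous solution for every
bounded $\dbar$-closed $(0,1)$-form $f$, and that the admissible H\"older exponents are exactly
the growth exponents of the Kobayashi metric. We also prove that the Bergman projection of $D$
is bounded on $L^p$, $1<p<\infty$, and on H\"older spaces, and that every boundary point of $D$
is a peak point. We assume neither convexity nor any special structure of the Levi form. The
proofs need only a plurisubharmonic version of uniform squeezing, so they also give a common
proof of theorems that had been established one class of domains at a time.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{S:intro}

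Let $D\subset\C^n$ be a bounded domain. The value $s_D(z)$ of its \emph{squeezing function}
\cite{DGZ} is the supremum of those $r$ for which some holomorphic embedding $F:D\to B^n(0,1)$
satisfies $F(z)=0$ and $F(D)\supset B^n(0,r)$. One calls $D$ \emph{holomorphic homogeneous
regular} (HHR) if $\inf_D s_D>0$; see \cite{LSY,Yeung}.

The guiding problem of the subject, as Bharali \cite{Bharali} presents it, is to find out how
much of the complex analysis of $D$ can be read off from $s_D$. On the geometric side much is
now known. The classical invariant metrics of an HHR domain are comparable \cite{Yeung}.
Qin \cite{Qin} has shown that a smoothly bounded pseudoconvex domain on which $s_D\to1$ at the
boundary is strongly pseudoconvex. Contractible HHR domains with finite-volume quotients have
been studied by Kuai--Liu--Wu \cite{KLW}. On the analytic side, the general results known to us
belong to the $L^2$ theory \cite{Yeung,Zimmer}. We show here that, on domains of finite
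D'Angelo type, the inequality $\inf s_D>0$ solves three classical problems that lie beyond
that theory.

\subsection{The Cauchy--Riemann equation}
Does $\dbar u=f$ have a bounded solution when $f$ is bounded? The answer is yes on strongly
pseudoconvex domains, by the work of Grauert--Lieb and Henkin, and no on some smoothly bounded
pseudoconvex domains \cite{Sibony}. For domains of finite type, H\"older estimates have been
proved under structural assumptions: in $\C^2$ \cite{FK,CNS}; for a diagonalisable Levi form,
with an arbitrarily small loss in the exponent \cite{FKM}; and for convex and lineally convex
domains \cite{DFF,Cumenge,DiFi}. Our first theorem replaces such assumptions by a
biholomorphically invariant one. We write $\kob_D$ for the Kobayashi metric, $\delta_D$ for the
distance to $\partial D$, and $\Lambda^\alpha(D)$ for the H\"older space of order $\alpha$.

\begin{theorem}\label{T:dbar}
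Let $D\Subset\C^n$ be an HHR domain with $\smoo^\infty$-smooth boundary of finite type. For
$\alpha\in(0,1)$, the following are equivalent.
\begin{enumerate}[leftmargin=27pt,label=$(\alph*)$]
\item There is a $c>0$ such that $\kob_D(z;\xi)\geq c\|\xi\|\,\delta_D(z)^{-\alpha}$ on
$D\times\C^n$.
\item Every $\dbar$-closed $(0,1)$-form $f$ with coefficients in $L^\infty(D)$ equals $\dbar u$
for some $u\in\Lambda^\alpha(D)$.
\item There is a $C>0$ such that, for every such $f$, the solution of $\dbar u=f$ of least
$L^2$-norm satisfies $\|u\|_{\Lambda^\alpha}\leq C\|f\|_\infty$.
\end{enumerate}
Moreover, these statements hold for some $\alpha>0$.
\end{theorem}

\subsection{The Bergman projection and peak points}
The other two problems have a similar history. $L^p$ and H\"older bounds for the Bergman
projection of a domain of finite type are known in $\C^2$ \cite{NRSW}, for convex domains
\cite{McS}, and for the completely geometrically separated domains of Charpentier--Dupain
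\cite{CD2}. Peak functions are known to exist in $\C^2$ \cite{BF,FMc} and at $h$-extendible
points \cite{Yu}.

\begin{theorem}\label{T:berg}
Let $D$ be as in Theorem~\ref{T:dbar}. Its Bergman projection is bounded on $L^p(D)$ for
$1<p<\infty$, and on $\Lambda^s(D)$ for $0<s<1$.
\end{theorem}

\begin{theorem}\label{T:peak}
Let $D$ be as in Theorem~\ref{T:dbar}. Every point of $\partial D$ is a peak point of
$A(D):=\mathcal{O}(D)\cap\smoo(\ov D)$.
\end{theorem}

\subsection{A weaker hypothesis}
Of an embedding $F:D\to B^n(0,1)$, we shall use only its inverse near $0$ and the function
$\|F\|^2$. This leads to the following definition.

\begin{definition}\label{D:weak}
A bounded pseudoconvex domain $D$ is \emph{weakly HHR} if there is a $c>0$ with the following
property. For each $a\in D$ there are a holomorphic embedding $\Phi_a:B^n(0,1)\to D$ with
$\Phi_a(0)=a$ and a plurisubharmonic function $\lambda_a:D\to[0,1]$ such that
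$\lambda_a(\Phi_a(\zt))-c\|\zt\|^2$ is plurisubharmonic.
\end{definition}

\begin{theorem}\label{T:weak}
Theorems~\ref{T:dbar}, \ref{T:berg} and~\ref{T:peak} remain true with ``weakly HHR'' in place
of ``HHR''.
\end{theorem}

The condition in Definition~\ref{D:weak} is not ours. It is the input to Catlin's estimates for
invariant metrics \cite{Catlin89}, and it is the basic tool in Zimmer's theory of domains with
bounded intrinsic geometry \cite{Zimmer}. The difficulty is that it says nothing about the
Euclidean shape of the charts $\Phi_a$, or about how that shape varies with $a$. The works cited
above rely on explicit knowledge of both.

The central step is Proposition~\ref{P:contract}. It says that translation along the inward
normal contracts the invariant metrics in every direction, at a uniform rate on every scale. We
prove it by enclosing each chart in a polynomial polyhedron of bounded degree and arguing by
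induction on scales. Differences of translates of the logarithm of the Bergman kernel then
supply bounded weights with large complex Hessians. These give pointwise estimates in spaces
that allow rapid growth at $\partial D$. Finally, the growth is removed by integrating many
times along the normal.

\section{Examples}\label{S:examples}

\subsection{Common notations}
We write $\|\cdot\|$ for the Euclidean norm, $B_r$ for $B^n(0,r)$, and $\Lv\varphi(\xi)$ for the
Levi form of a function $\varphi$. The real directional derivative along $v$ is $\partial_v$.
Integrals are taken with respect to Lebesgue measure. The symbols $\lesssim$ and $\approx$ hide
constants that do not depend on the points and vectors involved.

\subsection{Weakly HHR domains}
\begin{example}\label{Ex:HHR}
Every HHR domain is weakly HHR. It is pseudoconvex by \cite[Theorem~1]{Yeung}. If
$0<r<\inf s_D$ and $F$ is an embedding with $F(a)=0$ and $B_r\subset F(D)\subset B_1$, take
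$\Phi_a(\zt)=F^{-1}(r\zt)$ and $\lambda_a=\|F\|^2$. Bounded convex domains \cite{KZ}, bounded
$\C$-convex domains \cite{NA} and the family introduced in \cite{Bharali} are HHR. A
pseudoconvex domain of finite type in $\C^3$ need not be HHR \cite{FR}.
\end{example}

\begin{example}
A polydisc of Catlin's type, together with its bounded plurisubharmonic function of maximal
Hessian, is a pair $(\Phi_a,\lambda_a)$. Such pairs have been constructed on pseudoconvex
domains of finite type in $\C^2$ \cite{Catlin89} and on those with locally diagonalisable Levi
form \cite{CD1}; see also \cite{CD2}. For the latter class, Theorem~\ref{T:weak} gives the
H\"older estimate with no loss in the exponent.
\end{example}

\begin{example}
Domains with bounded intrinsic geometry are weakly HHR \cite{Zimmer}. They include all simply
connected domains that carry a complete K\"ahler metric of pinched negative sectional curvature.
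\end{example}

\section{Analytical preliminaries}\label{S:prelim}

From now on, $D$ is a smoothly bounded, weakly HHR domain of finite type. By
Example~\ref{Ex:HHR}, it suffices to prove the theorems in this setting. We denote the Bergman
projection by $\BP$ and the Bergman kernel by $K(z,w)$, and we put $K(z):=K(z,z)$ and
$V:=\log K$.

\begin{result}[H\"ormander; see \cite{Blocki} for this form]\label{R:hor}
Let $\varphi$ be plurisubharmonic on $D$. Let $f$ be a smooth $\dbar$-closed $(0,1)$-form with
$i\ov f\wedge f\leq H\,i\partial\dbar\varphi$, where $H\geq0$ is locally bounded. Then
$\dbar u=f$ has a solution with $\int|u|^2e^{-\varphi}\leq\int He^{-\varphi}$.
\end{result}

\begin{result}\label{R:known}
The following hold on every smoothly bounded pseudoconvex domain $D$ of finite type.
\begin{enumerate}[leftmargin=27pt,label=$(\alph*)$]
\item {\rm(Diederich--Forn{\ae}ss \cite{DF})} There are a smooth defining function $\rho$ and
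an $\eta>0$ such that $-(-\rho)^\eta$ is plurisubharmonic on $D$.
\item {\rm(Kohn \cite{Kohn})} A $\dbar$-closed $(0,1)$-form with coefficients in the Sobolev
space $H^k(D)$ equals $\dbar u$ for some $u\in H^k(D)$.
\item {\rm(Catlin \cite{Catlin87})} $\BP$ maps $\smoo^\infty(\ov D)$ into itself.
\item {\rm(Cho \cite{Cho})} Statement $(a)$ of Theorem~\ref{T:dbar} holds for some
$\alpha\in(0,1)$.
\end{enumerate}
\end{result}

\begin{result}[Bishop; see {\cite[Theorem~II.11.1]{Gamelin}}]\label{R:bishop}
Let $p\in\partial D$. Suppose there is a $C$ such that, for every neighbourhood $O$ of $p$, some
$H\in A(D)$ satisfies $H(p)=1$, $|H|\leq C$, and $|H|\leq1/2$ outside $O$. Then $p$ is a peak
point of $A(D)$.
\end{result}

We \textbf{fix} any $\alpha\in(0,1)$ for which Theorem~\ref{T:dbar}-$(a)$ holds. Put
$\sigma:=-\rho\,e^{-\|z\|^2}$ and $\psi:=-\log\sigma$. Thus $D=\{\sigma>0\}$, we have
$\sigma\approx\delta_D$ on $D$, and for some $c_0>0$
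\begin{equation}\label{E:psi}
\Lv\psi(\xi)\geq c_0\big(|\partial\psi(\xi)|^2+\|\xi\|^2\big).
\end{equation}
In particular, $\sigma^{c_0}$ is plurisuperharmonic. Let $g$ be the Bergman metric. We write
$|\xi|_z^2:=\Lv V(z;\xi)$ for its length, $|\cdot|_g$ for the dual norm on $1$-forms, and $d$ for
its distance.

The first lemma is standard; compare \cite{Catlin89,Zimmer}.

\begin{lemma}\label{L:charts}
The following hold uniformly in $a\in D$.
\begin{enumerate}[leftmargin=27pt,label=$(\alph*)$]
\item On $B_{3/4}$, the function $K_a:=(K\circ\Phi_a)|\det\Phi_a'|^2$ is $\approx1$ and has
bounded derivatives of every order, and $\Phi_a^*g$ is comparable to the Euclidean metric.
\item There is a plurisubharmonic function $G_a\leq0$ on $D$ such that
$G_a(\Phi_a(\zt))\leq\log\|\zt\|$ on $B_{3/4}$ and $\{G_a<-T\}\subset\Phi_a(B_{Ce^{-T}})$ for
$T>\log C$.
\item $\kob_D(a;\xi)\approx|\xi|_a$.
\end{enumerate}
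\end{lemma}

\begin{proof}
Take $\chi\in\smoo_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{7/8}$, and regard
$\zt=\Phi_a^{-1}$ as a coordinate. For a large constant $C_1$ and $\|\zt_0\|\leq3/4$, the function
$G=\chi\log\|\zt-\zt_0\|+C_1(\lambda_a-1)$ is plurisubharmonic on $D$. The choice $\zt_0=0$
gives $(b)$.

The upper bounds in $(a)$ follow from the mean value inequality and Cauchy's estimates. For the
lower bounds, let $Q$ be an affine function of $\zt$. Apply Result~\ref{R:hor} to
$\dbar\big(\chi Q\det(\Phi_a^{-1})'\big)$ with the weight $(2n+2)G+\lambda_a$. We obtain a
holomorphic $n$-form on $D$, of $L^2$-norm $\lesssim\sup_{B_1}|Q|$, with the same $1$-jet at
$\zt_0$ as $Q\,d\zt$. The extremal characterisations of $K$ and $g$ now give the lower bounds.

Finally, $\kob_D(a;\xi)\lesssim|\xi|_a$ by $(a)$. If $\phi$ is an analytic disc in $D$ with
$\phi(0)=a$, then $G_a(\phi(t))\leq\log|t|$. Hence $\|(\Phi_a^{-1}\circ\phi)'(0)\|\leq C$, which
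gives the reverse inequality.
\end{proof}

It follows that $g$ is complete and has bounded geometry, that its balls have at most
exponential volume growth, and that
\begin{equation}\label{E:metric}
\sigma(z)^{-\alpha}\|\xi\|\lesssim|\xi|_z\lesssim\sigma(z)^{-1}\|\xi\|.
\end{equation}
Choose a maximal $\eta$-separated subset $\{a_i\}$ of $(D,d)$, with $\eta$ small. It yields a
partition of unity $\{\vartheta_i\}$ with bounded overlap, such that $\vartheta_i$ is supported
in $\Phi_{a_i}(B_{1/4})$ and has uniformly bounded derivatives of every order in the charts.

The next lemma passes from a real-analytic function to its polarisation.

\begin{lemma}\label{L:three}
There is an $r=r(n)\in(0,1/4)$ with the following property. Let $H$ be holomorphic on
$B_{1/2}\times B_{1/2}$ with $|H|\leq S$. Let $0<\eps\leq S$, and suppose that
$|H(\zt,\ov\zt)|\leq\eps$ on a set $E\subset B_r$ having at least half the measure of $B_r$.
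Then $|H|\leq5\eps^{3/4}S^{1/4}$ on $B_r\times B_r$.
\end{lemma}

\begin{proof}
By the inequalities of Remez (see \cite{BG}) and Bernstein--Walsh, every polynomial $Q$ of degree
at most $j$ satisfies $\sup_{B_r\times B_r}|Q|\leq C_n^j\sup_E|Q(\zt,\ov\zt)|$. By scaling,
$C_n\geq2$ is independent of $r$. Take $2r=C_n^{-4}$, and choose $j\geq0$ with
$(2r)^{j+1}<\eps/S\leq(2r)^j$. On $B_r\times B_r$, the function $H$ differs from its Taylor
polynomial of degree $j$ by at most $2S(2r)^{j+1}\leq2\eps$. Hence
$|H|\leq5\eps C_n^j\leq5\eps(S/\eps)^{1/4}$ there.
\end{proof}

The last lemma is a Liouville theorem that is uniform over all polyhedra of a given degree. Let
$\mathcal P_m$ be the space of holomorphic polynomials on $\C^n$ of degree at most $m$. Given a
basis $Q=(Q_1,\dots,Q_k)$ of $\mathcal P_m$, write $\Pi_\Lambda:=\{\max_j|Q_j|<\Lambda\}$.

\begin{lemma}\label{L:poly}
Given $m\geq1$ and $T>0$, there is a $\Lambda>2$ with the following property. For every basis $Q$
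of $\mathcal P_m$ with $\Pi_2\neq\varnothing$, there are at most $m^n$ points
$x_i\in\Pi_\Lambda$ such that $\min_iu_i<-T$ on $\Pi_2$ whenever the functions $u_i\leq0$ are
plurisubharmonic on $\Pi_\Lambda$ and $u_i(x)\leq\log\|x-x_i\|+O(1)$ near $x_i$.
\end{lemma}

\begin{proof}
Suppose that, for each integer $\nu>2$, the statement with $\Lambda=\nu$ fails for a basis
$Q^\nu$. The map $Q^\nu/\nu$ embeds $\C^n$ properly in $\C^k$ as an algebraic manifold $W_\nu$ of
degree at most $m^n$, and ${\rm dist}(0,W_\nu)\to0$. By Bishop's compactness theorem
\cite[\S15.5]{Chirka}, a subsequence converges, locally in the Hausdorff sense, to an analytic
set $W\ni0$ of pure dimension $n$. In suitable linear coordinates there are balls
$B'\subset\C^n$ and $B''\subset\C^{k-n}$, centred at $0$, such that $B'\times B''$ lies in the
original unit polydisc and $W$ misses $\ov{B'}\times\partial B''$. For large $\nu$, so does
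$W_\nu$.

Put $\Omega:=(Q^\nu/\nu)^{-1}(B'\times B'')\subset\Pi_\nu$. The first $n$ coordinates of
$Q^\nu/\nu$ define a proper map $\pi:\Omega\to B'$. By B\'ezout's theorem it has at most
$\kappa:=m^n$ sheets. Also, $\Pi_2\subset\Omega$ and $\|\pi\|\leq C/\nu$ on $\Pi_2$, with $C$
independent of $\nu$.

Let $\{x_i\}=\pi^{-1}(0)$, and let $u_i$ be as in the statement. The function
\[
w(y):=\max_{x\in\pi^{-1}(y)}\sum\nolimits_iu_i(x)
\]
is non-positive and plurisubharmonic on $B'$. The multiplicity of $\pi$ at $x_i$ is at most
$\kappa$, so $\|x-x_i\|^\kappa=O(\|\pi(x)\|)$ near $x_i$. Thus
$w(y)\leq\kappa^{-1}\log\|y\|+O(1)$. The Schwarz lemma improves this to
$w(y)\leq\kappa^{-1}\log(\|y\|/r')$, where $r'$ is the radius of $B'$. Therefore
$\min_iu_i\leq\kappa^{-2}\log(C/(r'\nu))$ on $\Pi_2$. For large $\nu$ this contradicts the choice
of $Q^\nu$.
\end{proof}

\section{Inward translations}\label{S:geom}

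Fix a small $t_0>0$. A \emph{patch} is a pair $(U,v)$, where $U=B^n(p,t_0)$ for some
$p\in\partial D$ and $v$ is a unit vector at distance less than $1/2$ from the inward unit normal
at $p$. We write $U':=B^n(p,t_0/2)$ and $\tau_t(z):=z+tv$. We take $t_0$ so small that
$\partial_v\sigma\approx1$ on $B^n(p,20t_0)$, and that each $z\in D\cap U$ has the form
$q+s(z)v$ with $q\in\partial D$ and $0<s(z)<2t_0$. The function $s/\sigma$ is then smooth and
positive on $\ov{D\cap U}$.

\begin{proposition}\label{P:contract}
There are constants $C,\eps_0>0$ for which the following hold.
\begin{enumerate}[leftmargin=27pt,label=$(\alph*)$]
\item $|\partial\psi|_g\leq C$ on $D$.
\item For every patch, every $q\in\partial D\cap B^n(p,3t_0)$ and every $\xi\in\C^n$,
\[
|\xi|_{q+s'v}\leq C(s/s')^{\eps_0}|\xi|_{q+sv}\qquad(0<s\leq s'\leq3t_0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix the patch and $q$. No constant below depends on them. Write $a_s:=q+sv$ and
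$\Phi^s:=\Phi_{a_s}$, and note that $\sigma(a_s)\approx s$. Fix an integer $m\geq1/\alpha$. Let
$R(x,\ov x)$ be the Taylor polynomial of $\sigma$ at $q$ of degree $m$, and let $R(x,\ov y)$ be
its polarisation. With $r$ as in Lemma~\ref{L:three}, put $E_s:=\Phi^s(B_r)$ and
\[
A(s):=\max\Big\{s,\ \sup_{x,y\in E_s}|R(x,\ov y)|\Big\}.
\]
Define $A^*(s)$ in the same way with $\Phi^s(B_{1/2})$ in place of $E_s$. Our aim is to show that
$A(s)\lesssim s$.
\medskip

\noindent\textbf{Claim 1.} \emph{$\Phi^s(B_{3/4})\subset B^n(q,Cs^\alpha)$, and
$A(s)\lesssim s^{3/4}A^*(s)^{1/4}$.}
\smallskip

The function $(\sigma\circ\Phi^s)^{c_0}$ is superharmonic. Its mean over any ball centred at $0$
is therefore $\lesssim s^{c_0}$. Holomorphic maps decrease the Kobayashi metric, so
$\|(\Phi^s)'\|\lesssim(\sigma\circ\Phi^s)^\alpha$ on $B_{7/8}$. Since
$\|(\Phi^s)'\|^{c_0/\alpha}$ is subharmonic, we get $\|(\Phi^s)'\|\lesssim s^\alpha$ on
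$B_{3/4}$. This proves the inclusion.

It follows that $|\sigma(x)-R(x,\ov x)|\lesssim s$ on $E_s$. By Chebyshev's inequality,
$\sigma\circ\Phi^s\lesssim s$ on half of $B_r$. Now apply Lemma~\ref{L:three} to
$H(\zt,\ov{\zt'})=R\big(\Phi^s(\zt),\ov{\Phi^s(\zt')}\big)$.
\medskip

\noindent\textbf{Claim 2.} \emph{For each $\eta>0$ there are $L\geq1$ and $s_0>0$ such that, if
$s\leq s_0$ and $LA(s)\leq t\leq t_0$, then $\tau_t(\Phi^s(B_{1/2}))$ lies within $d$-distance
$\eta$ of $a_{s+t}$.}
\smallskip

Give $\mathcal P_m$ the supremum norm on $E_s$. Let $Q$ be an Auerbach basis, so that the $Q_j$
and their coefficient functionals all have norm $1$. Then $E_s\subset\Pi_2$, and
\[
R(x,\ov y)=\sum c_{ij}Q_i(x)\ov{Q_j(y)},\qquad x-q=\sum c_jQ_j(x),
\]
where $|c_{ij}|\leq A(s)$ and, by Claim~1, $\|c_j\|\lesssim s^\alpha$. Let $T$ be large, and let
$\Lambda$ be given by Lemma~\ref{L:poly}. On all of $\Pi_\Lambda$ we have
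\[
\|x-q\|\lesssim\Lambda s^\alpha,\qquad
|\sigma(x)|\lesssim\Lambda^2A(s)+(\Lambda s^\alpha)^{m+1}\lesssim\Lambda^{m+1}A(s).
\]
Hence there are $L$ and $s_0$, depending only on $\Lambda$ and $D$, such that $\tau_t$ maps both
$\Pi_\Lambda$ and $\Phi^s(B_{3/4})$ into $D$ when $s\leq s_0$ and $LA(s)\leq t\leq t_0$.

Apply Lemma~\ref{L:poly} with $u_i=G_{\tau_t(x_i)}\circ\tau_t$. By Lemma~\ref{L:charts}, the set
$\tau_t(E_s)$ is covered by $m^n$ balls of $d$-radius $\lesssim e^{-T}$. This set is connected and
contains $a_{s+t}$, so it lies within distance $\lesssim e^{-T}$ of $a_{s+t}$.

The function $G_{a_{s+t}}\circ\tau_t\circ\Phi^s$ is therefore at most $C-T$ on $B_r$. It is
non-positive and plurisubharmonic on $B_{3/4}$. By the two-constants theorem, it is at most
$c(C-T)$ on $B_{1/2}$, where $c=c(r)>0$. The claim follows from Lemma~\ref{L:charts}-$(b)$ on
taking $T$ large enough.
\medskip

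\noindent\textbf{Claim 3.} \emph{$A(s)\lesssim s$ for $0<s\leq3t_0$.}
\smallskip

Choose $\eta$ so that, for all $a$, the $\eta$-ball about $a$ lies in $\Phi_a(B_r)$. Take $L$ and
$s_0$ from Claim~2. As $R(q,\ov q)=0$, Claim~1 gives $A(s)\lesssim s^\alpha$. After shrinking
$s_0$, we thus have $t:=LA(s)\in[s,t_0]$ for all $s\leq s_0$.

Fix $s_1>0$, and let $M\geq1$ be the supremum of $A(s)/s$ over $[s_1,3t_0]$. It is finite. If
$s_1\leq s\leq s_0$, then $\tau_t(\Phi^s(B_{1/2}))\subset E_{s+t}$. Since $R$ is Lipschitz on
bounded sets,
\[
A^*(s)\leq A(s+t)+Ct\lesssim Mt\lesssim MA(s).
\]
Claim~1 now gives $A(s)\lesssim s^{3/4}(MA(s))^{1/4}$, that is, $A(s)/s\lesssim M^{1/3}$. The last
inequality is trivial for $s\geq s_0$. Hence $M\lesssim M^{1/3}$, and $M$ is bounded independently
of $s_1$. This proves the claim.
\medskip

To prove $(a)$, apply Cauchy's estimate to $\zt\mapsto R(\Phi^s(\zt),\ov{a_s})$ on $B_r$. By
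Claim~3, $|\partial_xR(a_s,\ov{a_s})(\xi)|\lesssim s|\xi|_{a_s}$. Also,
$\partial\sigma(a_s)-\partial_xR(a_s,\ov{a_s})=O(s^m)$. Thus $|\partial\sigma|_g\lesssim\sigma$ at
$a_s$, and every point near $\partial D$ has this form.

To prove $(b)$, combine Claim~3 with Claim~2 for a small $\eta$. By Cauchy's estimates, there are
$L'>1$ and $s_0'>0$ such that $|\xi|_{a_{L's}}\leq\frac12|\xi|_{a_s}$ for $s\leq s_0'$. Moreover,
$|\xi|_{a_{s'}}\lesssim|\xi|_{a_s}$ whenever $s\leq s'\leq3t_0$. For small $s$ this holds because
$\tau_{s'-s}\circ\Phi^s$ maps $B_{3/4}$ into $D$, and for the other $s$ it holds by compactness.
Iterating the first inequality and then applying the second gives $(b)$.
\end{proof}

\begin{lemma}\label{L:V}
For every unit vector $v$, the function $W:=\partial_vV$ satisfies
$|W|+|\partial W|_g\lesssim1/\sigma$ on $D$. Furthermore, $|\partial V|_g\lesssim1$.
\end{lemma}

\begin{proof}
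By Proposition~\ref{P:contract}-$(a)$, we have $\sigma\approx\sigma(a)$ on $\Phi_a(B_{3/4})$. So,
by \eqref{E:metric}, the holomorphic vector field $X:=(\Phi_a')^{-1}v$ is $O(1/\sigma(a))$ on
$B_{3/4}$. Constant fields have zero divergence, whence
$X(\det\Phi_a')=-({\rm div}X)\det\Phi_a'$. Therefore
\[
W\circ\Phi_a=2\,{\rm Re}\,(X\log K_a+{\rm div}X),
\]
and the first assertion follows from Lemma~\ref{L:charts}-$(a)$. For $z$ in a patch,
Proposition~\ref{P:contract}-$(b)$ now gives
\[
|\partial V_z(\xi)-\partial V_{z+t_0v}(\xi)|\leq\int_0^{t_0}|\partial W_{z+tv}(\xi)|\,dt
\lesssim|\xi|_z\int_0^\infty\frac{\sigma(z)^{\eps_0}\,dt}{(\sigma(z)+t)^{1+\eps_0}}
\lesssim|\xi|_z.
\]
The points $z+t_0v$ stay in a compact subset of $D$, so the second assertion follows.
\end{proof}

Thus $\log\sigma$ and $\log K$ are Lipschitz with respect to $d$. Integrating \eqref{E:metric}
along a geodesic, and recalling that the volume form of $g$ has density $\approx K$, we find a
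constant $\beta_0$ such that
\begin{gather}
\frac{\sigma(z)}{\sigma(a)}+\frac{K(z)}{K(a)}+\frac{\|z-a\|}{\sigma(a)^\alpha}
\lesssim e^{\beta_0d(z,a)}\qquad(z,a\in D),\label{E:slow}\\
K(a)\int_De^{-\beta_0d(\cdot,a)}\lesssim1\qquad(a\in D).\label{E:vol}
\end{gather}

\section{Weighted estimates}\label{S:weights}

\begin{lemma}\label{L:weight}
There is a constant $C_0$ with the following property. For every $A>0$ there are $N_0>0$ and
$\mu\in\smoo^\infty(D)$ such that $|\mu|\leq C_0$ and
$\Lv(\mu+N\psi)(z;\xi)\geq A|\xi|_z^2$ for all $N\geq N_0$.
\end{lemma}

\begin{proof}
Work in a patch. For $0<\theta\leq1$, put $z_\theta:=z-(1-\theta)s(z)v$ and
$V_\theta(z):=V(z_\theta)$. By the chain rule,
\[
\big|\Lv V_\theta(\xi)-|\xi|_{z_\theta}^2\big|\leq
2|\partial W(\xi)|\,|\partial s(\xi)|+|\partial_vW|\,|\partial s(\xi)|^2+|W|\,|\Lv s(\xi)|,
\]
where $W$ and its derivatives are evaluated at $z_\theta$. The function $\log s+\psi$ is smooth
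up to $\partial D$, so \eqref{E:psi} gives
$|\partial s(\xi)|^2/s^2+|\Lv s(\xi)|/s\lesssim\Lv\psi(\xi)$. From Lemma~\ref{L:V} we obtain
\[
\big|\Lv V_\theta(\xi)-|\xi|^2_{z_\theta}\big|\leq\tfrac14|\xi|^2_{z_\theta}+C_\theta\Lv\psi(\xi),
\qquad
|\partial V_\theta(\xi)|^2\leq C|\xi|^2_{z_\theta}+C_\theta\Lv\psi(\xi).
\]

By Proposition~\ref{P:contract}-$(b)$, there is an $L$ such that
$|\xi|_{z_{L\theta}}\leq\frac12|\xi|_{z_\theta}$ for all $\theta\leq1/L$. Put
$\mu_\theta:=V_\theta-V_{L\theta}$. Since $|W|\lesssim1/\sigma$, we have
$|\mu_\theta|\lesssim\log L$, \textbf{independently} of $\theta$. Also,
$\Lv\mu_\theta(\xi)\geq\frac7{16}|\xi|^2_{z_\theta}-C_\theta\Lv\psi(\xi)$. For a real-valued
$\chi\in\smoo_c^\infty(U)$, the Cauchy--Schwarz inequality and
Proposition~\ref{P:contract}-$(b)$ give
\[
\Lv(\chi^2\mu_\theta)(\xi)+C_\theta\Lv\psi(\xi)\geq\tfrac14\chi^2|\xi|^2_{z_\theta}
\geq c\,\theta^{-2\eps_0}\chi^2|\xi|_z^2
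\]
after we enlarge $C_\theta$. Here $c>0$ is independent of $\theta$.

Let $\mu$ be the sum of the functions $\chi^2\mu_\theta$ over finitely many patches, with
$\sum\chi^2\geq1$ near $\partial D$ and $\theta$ small. On the remaining compact part of $D$ we
have $|\xi|_z^2\lesssim\Lv\psi(\xi)$, so it suffices to take $N_0$ large.
\end{proof}

Let $A^2_N$ be the space of holomorphic functions in $L^2(D,\sigma^N)$, and let $K_N$ be its
reproducing kernel. From here on, implicit constants may depend on $N$.

\begin{proposition}\label{P:weighted}
Let $\beta>0$. The following hold for all sufficiently large real numbers $N$.
\begin{enumerate}[leftmargin=27pt,label=$(\alph*)$]
\item If $f$ is a smooth $\dbar$-closed $(0,1)$-form with $|f|_g\leq\sigma^{-N/2}$, then
$\dbar u=f$ has a solution with $|u|\lesssim\sigma^{-N/2}$.
\item $|K_N(z,a)|\lesssim K(a)\big(\sigma(z)\sigma(a)\big)^{-N/2}e^{-\beta d(z,a)}$, and
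$K_N(a,a)\approx K(a)\sigma(a)^{-N}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\gamma:=2\beta+\beta_0$. We first show that every smooth $u\in L^2(D,\sigma^N)$ that is
orthogonal to $A^2_N$ satisfies
\begin{equation}\label{E:agmon}
\int|u|^2e^{-\gamma d(\cdot,z)}\sigma^N\lesssim\int|\dbar u|_g^2\,e^{-\gamma d(\cdot,z)}\sigma^N
\qquad(z\in D).
\end{equation}
The argument is that of Berndtsson--Charpentier \cite{BC}. The function
$\varphi:=\gamma\sum_id(a_i,z)\vartheta_i\geq0$ differs from $\gamma d(\cdot,z)$ by a bounded
amount. Its gradient and Levi form are bounded with respect to $g$, uniformly in $z$. Put
$u_1:=ue^{-\varphi}$. Apply Result~\ref{R:hor} with the weight $\mu+N\psi-\varphi$, where $\mu$
comes from Lemma~\ref{L:weight} and $A$ is large. This gives $u_2$ with $\dbar u_2=\dbar u_1$ and
\[
\int|u_2|^2e^{\varphi}\sigma^N\leq\frac{2e^{2C_0}}{A}
\int|\dbar u-u\dbar\varphi|_g^2\,e^{-\varphi}\sigma^N.
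\]
We may assume that the right-hand side is finite. Then $u_1-u_2\in A^2_N$, so
$\int|u|^2e^{-\varphi}\sigma^N=\int u\ov{u_2}\,\sigma^N$. By the Cauchy--Schwarz inequality,
$\int|u|^2e^{-\varphi}\sigma^N\leq\int|u_2|^2e^\varphi\sigma^N$. As $C_0$ does not depend on $A$,
we can take $A$ large enough to absorb the term $u\dbar\varphi$. This proves \eqref{E:agmon}.

For $(a)$, Result~\ref{R:hor} and Lemma~\ref{L:weight} give a solution in $L^2(D,\sigma^N)$. Let
$u$ be the solution of least norm. By \eqref{E:agmon} and \eqref{E:vol}, the function
$\sigma(z)^{N/2}u\circ\Phi_z$ is bounded in $L^2(B_{1/2})$, uniformly in $z$. Its
$\dbar$-derivative is uniformly bounded on $B_{1/2}$. Hence so is its value at $0$.

For $(b)$, fix a real radial function $\chi\in\smoo_c^\infty(B_{1/2})$ of integral $1$, and put
\[
\Theta:=(\chi\circ\Phi_a^{-1})\,|\det(\Phi_a^{-1})'|^2\,\sigma^{-N}.
\]
Then $\int h\Theta\sigma^N=h(a)$ for holomorphic $h$, so $u:=\Theta-K_N(\cdot,a)$ is orthogonal to
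$A_N^2$. By Section~\ref{S:geom}, we have
$|\Theta|+|\dbar\Theta|_g\lesssim K(a)\sigma(a)^{-N}$, and the support of $\Theta$ has measure
$\lesssim1/K(a)$. The mean value inequality in the chart $\Phi_z$ and \eqref{E:agmon} give
\[
|K_N(z,a)|^2\lesssim K(z)\sigma(z)^{-N}K(a)\sigma(a)^{-N}e^{-\gamma d(z,a)}.
\]
The upper bound now follows from \eqref{E:slow}. For the lower bound on $K_N(a,a)$, repeat the
proof of Lemma~\ref{L:charts}-$(a)$ with $N\psi$ added to the weight. This is legitimate because
$\psi$ is plurisubharmonic and has bounded oscillation on the support of the cut-off used there.
\end{proof}

We shall remove the weights by integration. Given a patch and a function or form $F$ on $D$,
define $I_0F:=F$ and
\[
I_jF(z):=\frac{(-1)^j}{(j-1)!}\int_0^{t_0}t^{j-1}F(z+tv)\,dt\qquad(z\in D\cap U,\ j\geq1).
\]
These operators commute with $\dbar$ and with all partial derivatives. Integration by parts gives
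\begin{equation}\label{E:taylor}
\partial_vI_{j+1}F=I_jF-\frac{(-t_0)^j}{j!}\,F\circ\tau_{t_0}.
\end{equation}

\section{The proof of Theorem~\ref{T:berg}}\label{S:berg}

Take $\beta$ large in terms of $\beta_0$, $n$ and $\alpha$. Then take an even integer $N=2\ell$,
with $\ell\geq2$, for which Proposition~\ref{P:weighted} holds. Fix a patch, and a real-valued
$\chi\in\smoo_c^\infty(U)$ that equals $1$ near $\ov{U'}$. Let
$Z:=\sum v_j\,\partial/\partial z_j$, which agrees with $\partial_v$ on holomorphic functions.
For $a\in D\cap U'$, define
\[
\kappa:=\sigma(a)^\ell K_N(\cdot,a),\qquad k_j:=I_{\ell+j}\kappa\quad(j=0,1).
\]

\noindent\textbf{Claim 1.} \emph{The functions $k_j$ are bounded and holomorphic on $D\cap U$.
For $i,j\in\{0,1\}$ and $-1<s<1$,
\begin{equation}\label{E:L1}
\int_{D\cap U}|k_j(z)|\,\sigma(z)^s\,\|z-a\|^i\lesssim\sigma(a)^{j+s+i\alpha}.
\end{equation}
The functions $Z^\ell k_0-\kappa$ and $Zk_1-k_0$ are $O(\sigma(a))$ on $D\cap U$. The functions
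$k_0$ and $\sigma^\ell\kappa$ are $O(\sigma(a))$ wherever $\chi\neq1$.}
\smallskip

Write $y=z+tv$, so that $\sigma(y)\approx\sigma(z)+t$. By Proposition~\ref{P:weighted}-$(b)$ and
\eqref{E:slow},
\[
|k_j(z)|\lesssim K(a)\int_0^{t_0}\sigma(y)^{j-1}e^{-\beta d(y,a)}\,dt,\qquad
\|z-a\|\lesssim\sigma(a)^\alpha e^{\beta_0d(y,a)}.
\]
For fixed $a$ the integrand is bounded, by \eqref{E:slow}. For fixed $y$, the integral of
$\sigma(y-tv)^s$ over those $t\in[0,t_0]$ with $y-tv\in D\cap U$ is $\lesssim\sigma(y)^{1+s}$. So
\eqref{E:L1} follows from Fubini's theorem, \eqref{E:slow} and \eqref{E:vol}.

Suppose that $\chi(z)\neq1$, or that $y$ lies in a fixed compact subset of $D$. In either case
$e^{-\beta_0d(y,a)}\lesssim\sigma(a)^\alpha$. Since $K(a)\lesssim\sigma(a)^{-2n}$ and $\beta$ is
large, the remaining assertions follow from Proposition~\ref{P:weighted}-$(b)$, \eqref{E:taylor}
and Cauchy's estimates.
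\medskip

Put $b:=Z^\ell\ov Z{}^\ell(\chi\sigma^{2\ell})$ and $b_a:=b-b(a)\chi$. The functions $b_a$ are
bounded in $\smoo^1$ and supported in ${\rm supp}\,\chi$, and $b_a(a)=0$.
\medskip

\noindent\textbf{Claim 2.} \emph{If $u\in\smoo^\infty(\ov D)$ and $h=\BP u$, then}
\begin{equation}\label{E:rep}
\sigma(a)^\ell Z^\ell h(a)=\int_{D\cap U}\big(b(a)\chi u+b_ah\big)\ov{k_0}
+O\big(\sigma(a)\|u\|_2\big).
\end{equation}

By Result~\ref{R:known}-$(c)$, $h\in\smoo^\infty(\ov D)$. Cauchy's estimates give
$\|\sigma^\ell Z^\ell h\|_2\lesssim\|u\|_2$. Hence, by the reproducing property and Claim~1,
\[
\sigma(a)^\ell Z^\ell h(a)=\int_D Z^\ell h\;\ov\kappa\,\sigma^{2\ell}
=\int_{D\cap U}\chi\sigma^{2\ell}\,Z^\ell\ov Z{}^\ell\big(h\ov{k_0}\big)
+O\big(\sigma(a)\|u\|_2\big).
\]
Integrate by parts $2\ell$ times. There are no boundary terms, since the derivatives of
$\sigma^{2\ell}$ of order less than $2\ell$ vanish on $\partial D$. To justify this step, first
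replace $k_0$ by $k_0\circ\tau_t$ and then let $t\to0^+$, using that $k_0$ and
$\sigma^\ell Z^\ell k_0$ are bounded. The last integral thus equals $\int bh\ov{k_0}$.

By Claim~1, $\dbar(\chi k_0)=O(\sigma(a))$. So, by Result~\ref{R:hor}, $\chi k_0$ lies within
$O(\sigma(a))$ of a holomorphic function in $L^2(D)$. Since $h-u$ is orthogonal to such functions,
$\int(h-u)\chi\ov{k_0}=O(\sigma(a)\|u\|_2)$. This proves the claim.
\medskip

The vector $v$ may vary in an open subset of the unit sphere. Finitely many of the corresponding
operators $Z^\ell$ span all holomorphic derivatives of order $\ell$. Hence \eqref{E:rep} controls
$\nabla^\ell h$ near $\partial D$. On compact subsets of $D$, every derivative of $h$ is
$O(\|u\|_2)$.
\smallskip

\emph{The $L^p$ estimate.} Let $0<s<1/2$, and let $u\in\smoo_c^\infty(D)$ satisfy
$|u|\leq\sigma^{-s}$, so that $\|u\|_2\lesssim1$. The number $M:=\sup\sigma^s|h|$ is finite. Put
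$\gamma:=\min\{\alpha,s/2\}$. By \eqref{E:rep} and \eqref{E:L1},
$|\nabla^\ell h|\lesssim\sigma^{-s-\ell}(1+M\sigma^\gamma)$. Integrating $\ell$ times along
normals gives $\sigma^s|h|\lesssim1+M\sigma^\gamma$. Near $\partial D$ the term containing $M$ can
be absorbed, and elsewhere $|h|\lesssim1$. Thus $M\lesssim1$. Taking the supremum over $u$, we get
\[
\int_D|K(z,\cdot)|\,\sigma^{-s}\lesssim\sigma(z)^{-s}\qquad(0<s<1/2).
\]
Schur's test, with a small negative power of $\sigma$, shows that $\BP$ is bounded on $L^p(D)$ for
$1<p<\infty$.
\smallskip

\emph{The H\"older estimate.} The field $Y:=\ov Z-(\ov Z\sigma/Z\sigma)Z$ is tangent to
$\partial D$, and $Y\ov{k_1}=\ov{Zk_1}$. Integration by parts, justified as before, gives
\begin{equation}\label{E:cancel}
\Big|\int F\ov{k_0}\Big|\lesssim\int\big(|F|+|\nabla F|\big)|k_1|+\sigma(a)\|F\|_1
\end{equation}
for all $F\in W^{1,1}(D)$ that vanish outside ${\rm supp}\,\chi$.

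Let $0<s<1$, and let $u\in\smoo^\infty(\ov D)$ satisfy $\|u\|_{\Lambda^s}\leq1$. Write $u=u'+u''$,
where $u'$ is the harmonic extension of $u|_{\partial D}$. Then $|u'|\leq1$,
$|\nabla u'|\lesssim\sigma^{s-1}$ and $|u''|\lesssim\sigma^s$. By \eqref{E:cancel} and
\eqref{E:L1}, we have $|\int\chi u\ov{k_0}|\lesssim\sigma(a)^s$.

Now let $M:=\sup\sigma^{1-s}|\nabla h|$, which is finite. For $F=b_ah$,
\[
|F|+|\nabla F|\lesssim(1+M)\big(1+\|z-a\|\,\sigma^{s-1}\big).
\]
Hence $|\int F\ov{k_0}|\lesssim(1+M)\sigma(a)^{s+\gamma}$, where now
$\gamma:=\min\{\alpha,(1-s)/2\}$. So \eqref{E:rep} gives
$|\nabla^\ell h|\lesssim\sigma^{s-\ell}(1+M\sigma^\gamma)$, and therefore
$\sigma^{1-s}|\nabla h|\lesssim1+M\sigma^\gamma$. As before, $M\lesssim1$. By the
Hardy--Littlewood lemma, $\|h\|_{\Lambda^s}\lesssim1$.

Every element of $\Lambda^s(D)$ is a uniform limit of functions in $\smoo^\infty(\ov D)$ whose
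$\Lambda^s$-norms are bounded by a fixed multiple of its own. This completes the proof.\qed

\section{The proofs of Theorems~\ref{T:dbar} and~\ref{T:peak}}\label{S:dbar}

We first solve $\dbar u=f$ for a class of forms that, by \eqref{E:metric}, contains all bounded
$\dbar$-closed ones.

\begin{proposition}\label{P:solve}
Let $f$ be a $\dbar$-closed $(0,1)$-form with measurable coefficients and
$|f|_g\leq\sigma^\alpha$. Then $\dbar u=f$ has a solution with
$\|u\|_{\Lambda^\alpha}\lesssim1$.
\end{proposition}

\begin{proof}
By the open mapping theorem, it suffices to find a solution in $\Lambda^\alpha(D)$. Constants in
this proof may therefore depend on $f$.

We begin by reducing to smooth data. Solving in the chart $\Phi_{a_i}$, we find $u_i$ with
$\dbar u_i=f$ and $|u_i|\lesssim\sigma^\alpha$ on $\Phi_{a_i}(B_{1/2})$. Put
$u^0:=\sum\vartheta_iu_i$ and $f^0:=f-\dbar u^0$. On $\Phi_{a_j}(B_{1/2})$ we have
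$f^0=\sum_i(u_j-u_i)\dbar\vartheta_i$, and the differences $u_j-u_i$ are holomorphic. So $f^0$ is
smooth, and its derivatives of every order in the charts are $O(\sigma^\alpha)$.

A Euclidean partial derivative of a form is its Lie derivative along a constant vector field. As
in the proof of Lemma~\ref{L:V}, such a field and its derivatives are $O(1/\sigma)$ in the charts.
Hence, for every real multi-index $J$,
\[
|\partial^Jf^0|_g\leq C_J\,\sigma^{\alpha-|J|}.
\]
Moreover, $|u^0|\lesssim\sigma^\alpha$ and $\|\dbar u^0\|\lesssim\sigma^{\alpha-1}$. Interior
estimates on the balls $B^n(z,\delta_D(z)/2)$ show that $u^0\in\Lambda^\alpha(D)$.

Fix an integer $\ell>n+4$ such that Proposition~\ref{P:weighted}-$(a)$ holds for all
$N\geq2(\ell-n-3)$. Say that a smooth $\dbar$-closed form $\omega$ has \emph{order $s$} if
$|\partial^J\omega|_g\leq C_J\,\sigma^{s-|J|}$ whenever $|J|\geq\ell$. Thus $f^0$ has order
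$\alpha$.
\medskip

\noindent\textbf{Claim.} \emph{Let $\omega$ have order $s\in[\alpha,n+3]$. Then
$\omega=\dbar u+\omega'$, where $u\in\Lambda^\alpha(D)$, the form $\omega'$ has order $s+\alpha$,
and $\partial^J\omega'$ has bounded coefficients for $|J|<s$.}
\smallskip

Let $u^*$ be any smooth solution of $\dbar u^*=\omega$ on $D$, and fix a patch $(U,v)$. By
Proposition~\ref{P:weighted}-$(a)$, there is a function $F$ on $D$ with
$\dbar F=\partial_v^\ell\omega$ and $|F|\lesssim\sigma^{s-\ell}$. Interior estimates and
\eqref{E:metric} give $|\partial^JF|\leq C_J\,\sigma^{s-\ell-|J|}$ for all $J$. By
\eqref{E:taylor}, the function
\[
u_U:=I_\ell F+\sum_{j<\ell}\frac{(-t_0)^j}{j!}\,(\partial_v^ju^*)\circ\tau_{t_0}
\]
solves $\dbar u_U=\omega$ on $D\cap U$. It satisfies
\[
|\partial^Ju_U(z)|\leq C_J\Big(1+\int_0^{t_0}(\sigma(z)+t)^{s-1-|J|}\,dt\Big).
\]
Consequently $|\nabla u_U|\lesssim\sigma^{\alpha-1}$, the derivatives $\partial^Ju_U$ are bounded
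for $|J|<s$, and $|\partial^Ju_U|\leq C_J\,\sigma^{s-\max\{|J|,\ell\}}$ for all $J$.

Take a finite smooth partition of unity $\{\chi_U\}$ on $\ov D$, subordinate to patches and to one
set $U\Subset D$. On the latter set, let $u_U:=u^*$. Put $u:=\sum\chi_Uu_U$ and
$\omega':=-\sum u_U\,\dbar\chi_U$. By \eqref{E:metric},
$|\partial^J\dbar\chi_U|_g\leq C_J\,\sigma^\alpha$. The claim follows from the Leibniz rule and
the Hardy--Littlewood lemma.
\medskip

Apply the claim with $s=\alpha,2\alpha,\dots$, ending with the first $s>n+2$. The form that
remains has coefficients in $H^{n+2}(D)$. By Result~\ref{R:known}-$(b)$, it is $\dbar$ of a
function in $H^{n+2}(D)\subset\smoo^1(\ov D)$.
\end{proof}

The next proof uses translated kernels as approximate peak functions, in the spirit of
Forn{\ae}ss--McNeal \cite{FMc}.

\begin{proof}[The proof of Theorem~\ref{T:peak}]
Fix a patch, and take $\chi$ and $N$ as in Section~\ref{S:berg}. Let $t>0$ be small, and let
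$a\in\ov D\cap U'$ satisfy $\sigma(a)\leq t$. Define
\[
h(z):=\frac{K_N(z+tv,\,a+tv)}{K_N(a+tv,\,a+tv)}.
\]
This function is holomorphic near $\ov D\cap U$, and $h(a)=1$. By
Proposition~\ref{P:weighted}-$(b)$,
\begin{equation}\label{E:bump}
|h(z)|\lesssim\Big(\frac{t}{\sigma(z)+t}\Big)^{N/2}e^{-\beta d(z+tv,\,a+tv)}
\qquad(z\in\ov D\cap U).
\end{equation}
By \eqref{E:slow}, $h\to0$ as $t\to0$, uniformly in $a$ and $z$ as long as $\|z-a\|$ is bounded
below. In particular, $\|h\,\dbar\chi\|_\infty\to0$. Proposition~\ref{P:solve} gives
$w\in\smoo(\ov D)$ with $\dbar w=h\,\dbar\chi$ and $\|w\|_\infty\to0$. Then
\[
H_{a,t}:=\frac{\chi h-w}{1-w(a)}
\]
belongs to $A(D)$, equals $1$ at $a$, and is bounded independently of $a$ and $t$.

Take $a=p$, the centre of the patch. As $t\to0$, the functions $H_{p,t}$ tend to $0$ uniformly
outside each neighbourhood of $p$. By Result~\ref{R:bishop}, $p$ is a peak point.
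\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:dbar}]
Statement $(a)$ holds for some exponent by Result~\ref{R:known}-$(d)$. Suppose that it holds for
$\alpha$, and let $u$ be given by Proposition~\ref{P:solve}. The solution of least norm is
$u-\BP u$, so $(c)$ follows from Theorem~\ref{T:berg}. Clearly $(c)$ implies $(b)$.

Now suppose that $(b)$ holds with an exponent $\alpha'\in(0,1)$. Fix a patch, and let
$a\in D\cap U'$ with $t:=\sigma(a)$ small. Let $H:=H_{a,t}$ be as in the previous proof. By
\eqref{E:bump}, there is a constant $L$ such that $|H(a+Ltv)|\leq1/2$ for all small $t$. By Claim~1
of Section~\ref{S:geom}, $\Psi:=\tau_{Lt}\circ\Phi_a$ maps $B_{1/2}$ into $D$. The holomorphic
function $E:=H\circ\Phi_a-H\circ\Psi$ is uniformly bounded on $B_{1/2}$, and $|E(0)|\geq1/2$. So
$|E|\geq1/4$ on a ball $B_{r'}$ that does not depend on $a$.

Fix $j\in\{1,\dots,n\}$. By $(b)$ and the open mapping theorem, $\dbar u=H\,d\ov z_j$ has a
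solution with $\|u\|_{\Lambda^{\alpha'}}\lesssim1$. The function $u-\ov z_jH$ is holomorphic.
Writing $\Phi_{a,j}$ for the $j$-th component of $\Phi_a$, we see that
\[
u\circ\Phi_a-u\circ\Psi-\ov{\Phi_{a,j}}\,E
\]
is holomorphic on $B_{1/2}$. On the other hand,
$|u\circ\Phi_a-u\circ\Psi|\lesssim t^{\alpha'}$. Thus, on $B_{r'}$, the function
$\ov{\Phi_{a,j}}$ is within $O(t^{\alpha'})$ of a holomorphic function. Multiplying by $\zt_k$ and
integrating over $B_{r'}$ gives $|\partial\Phi_{a,j}/\partial\zt_k(0)|\lesssim t^{\alpha'}$. Hence
$\|\Phi_a'(0)\|\lesssim\sigma(a)^{\alpha'}$ for all $a$ near $\partial D$. By
Lemma~\ref{L:charts}, this is $(a)$ with the exponent $\alpha'$.
\end{proof}

Sections~\ref{S:prelim}--\ref{S:dbar} assume only that $D$ is weakly HHR, so Theorem~\ref{T:weak}
is proved as well.

\section{A few questions}\label{S:ques}

Our argument treats $(0,1)$-forms only. In higher degrees the solution is itself a form, and the
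passage from its invariant norm to its Euclidean coefficients loses a power of $\delta_D$.

\begin{question}
Do H\"older estimates hold for $(0,q)$-forms, $q\geq2$, on every smoothly bounded HHR domain of
finite type?
\end{question}

Theorem~\ref{T:dbar} identifies the admissible exponents in terms of the Kobayashi metric. In
$\C^2$ and on convex domains, the largest one is the reciprocal of the maximal type.

\begin{question}
Is this so for every smoothly bounded, weakly HHR domain of finite type in $\C^n$, $n\geq2$?
\end{question}

Finally, we have produced many bounded holomorphic functions from plurisubharmonic data, but no
injective maps.

\begin{question}
Is every smoothly bounded, weakly HHR domain of finite type in $\C^n$ an HHR domain?
\end{question}

\end{document}
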